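\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\kUnd}{\underline{k}}
\newcommand{\dUnd}{\underline{d}}
\newcommand{\jUnd}{\underline{j}}
\newcommand{\Slwk}{\mathrm{Slide}^\omega(\kUnd)}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
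\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\MV}{MV}

\title[Toric degenerations of $\Mbar_{0,n+3}$]{Toric degenerations of $\Mbar_{0,n+3}$ and an insertion rule on weighted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n$, the moduli space $\Mbar_{0,n+3}$ of stable pointed rational curves degenerates to an irreducible projective toric variety. The degeneration exists for an explicit range of polarizations coming from the Kapranov embedding, and on an open cone of ample classes around them. We describe the toric limit by an insertion rule on weighted trivalent trees. This gives convex polytopes of Gelfand--Tsetlin shape whose volumes enumerate slide trees.

We also show that, for large $n$, the finite generation property behind the construction fails on every neighborhood of the log canonical class.
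\end{abstract}

\maketitle

\section{Introduction}

Let $X_n=\Mbar_{0,n+3}$ be the moduli space of stable complex rational curves marked by $a,b,c,1,\ldots,n$. The iterated Kapranov map embeds $X_n$ in $\PP^1\times\PP^2\times\cdots\times\PP^n$, and the \textbf{omega class} $\omega_r$ is the hyperplane class of the $r$th factor. The multidegrees of this embedding count several families of trees.

\begin{proposition}[From \cite{GGLslide} and \cite{GGLtour}]\label{prop:known}
Let $\kUnd=(k_1,\ldots,k_n)$ consist of nonnegative integers with sum $n$. Then $\int_{X_n}\omega_1^{k_1}\cdots\omega_n^{k_n}$ equals the number $|\Slwk|$ of slide trees of type $\kUnd$, and also the number of tournament trees of type $\kUnd$.
\end{proposition}

These numbers were first computed in \cite{CGM}, and Reimer-Berg \cite{RB} matched the two families of trees by an insertion algorithm. More general products, the Kapranov degrees, are treated in \cite{BELL,GLRS}.

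For flag varieties, the corresponding intersection numbers are all governed by one convex object. A flag variety degenerates to the toric variety of a Gelfand--Tsetlin polytope, lattice points index a basis of sections, and the volume of the polytope determines the cohomology ring (see \cite{HK,KST}). We construct such a degeneration for $X_n$.

Some of the usual sources of toric degenerations are unavailable here. No torus acts nontrivially on $X_n$ for $n\geq2$, and $X_n$ is not a Mori dream space for $n\geq7$ \cite{CT,HKL}. Toric degenerations are known for the GIT quotients of $(\PP^1)^{n+3}$ \cite{FH}, which are contractions of $X_n$. The space $X_n$ itself degenerates to the space of cactus flower curves \cite{IKLPR}, and, like any projective variety, to a variety with a torus action of complexity one \cite{KMM}. The latter construction cannot in general be continued to a toric variety. Cavey and Genlik \cite{CG} attach polytopes to divisors on $X_n$, but these record boundary expressions and serve a different purpose. To our knowledge, no irreducible toric degeneration of $X_n$ was known for general $n$, for any polarization.

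We use the flag of boundary strata $X_n\supset X_{n-1}\supset\cdots\supset X_0$ along which $n,n-1,\ldots,1$ collide with $a$ in turn. It defines a valuation $\nu$, and hence a value semigroup $S(L)$ and a Newton--Okounkov body $\Delta(L)\subset\RR^n$ for each ample class $L$ (see Section \ref{sec:NO}). Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $L=d_1\omega_1+\cdots+d_n\omega_n$, where the integers $\dUnd=(d_1,\ldots,d_n)$ satisfy
\begin{equation}\label{eq:steep}
d_r>3\sum_{l>r}(l-1)d_l\qquad\text{for }1\leq r\leq n.
\end{equation}
\begin{enumerate}
\item The semigroup $S(L)$ is finitely generated, so $\Delta(L)$ is a rational polytope.
\item For all large $m$, the values of $\nu$ on $H^0(X_n,mL)$ are exactly the $m\dUnd$-patterns of Definition \ref{def:legal}.
\item There is a flat projective family over $\mathbb{A}^1$ whose nonzero fibers are $\Mbar_{0,n+3}$ and whose zero fiber is the reduced and irreducible toric variety $\Proj\CC[S(L)]$.
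\end{enumerate}
\end{theorem}

Condition \eqref{eq:steep} holds, for example, when $d_n\geq1$ and $d_r\geq(3r+1)d_{r+1}$ for all $r<n$. As in \cite{And}, toric varieties need not be normal. Patterns are defined by inserting leaves into weighted trees, and they are cut out by a triangular system of inequalities (Corollary \ref{cor:GT}).

\begin{corollary}\label{cor:volume}
For $L$ as in Theorem \ref{thm:main},
\[
n!\,\Vol\Delta(L)=\sum_{\kUnd}\binom{n}{k_1,\ldots,k_n}\,|\Slwk|\,d_1^{k_1}\cdots d_n^{k_n}.
\]
Moreover, $X_n$ with a Fubini--Study form induced by $L$ carries a completely integrable system, in the sense of \cite{HK}, with image $\Delta(L)$.
\end{corollary}

Our second main result concerns how the polytopes vary with $L$. Call an ample class \textbf{tame} if it is interior to a cone of divisor classes whose joint value semigroup is finitely generated (Definition \ref{def:tame}). Every tame class gives a toric degeneration. A \textbf{virtual polytope} is a formal Minkowski difference of polytopes, and we normalize mixed volumes by $\MV(P,\ldots,P)=n!\Vol P$.

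\begin{theorem}\label{thm:linear}
Every class satisfying \eqref{eq:steep} is tame. There is a full-dimensional cone of ample classes on which the bodies $\Delta(L)$ are polytopes and $\Delta(L+L')=\Delta(L)+\Delta(L')$. The linear extension $P$ of $\Delta$ from this cone to $\Pic(X_n)_\RR$, with values in virtual polytopes, satisfies
\[
\int_{X_n}D_1\cdots D_n=\MV\bigl(P(D_1),\ldots,P(D_n)\bigr)
\]
for all divisor classes $D_1,\ldots,D_n$.
\end{theorem}

Thus one family of Newton--Okounkov polytopes computes every Kapranov degree. Finally, some restriction on the polarization is necessary for tameness.

\begin{theorem}\label{thm:kappa}
For $n\geq8$, the log canonical class $\kappa=\omega_1+\cdots+\omega_n$ is not tame.
\end{theorem}

This does not decide whether the single polarized variety $(X_n,\kappa)$ has a toric degeneration, and we leave that question open.

We prove Theorem \ref{thm:main} by descending the tower of forgetting maps, filtering at each step by the order of vanishing along a section. This strategy is familiar from towers of $\PP^1$-bundles; see \cite{MSS} for finite generation on Bott--Samelson varieties. In our tower the fibers break, so the graded pieces are ideal sheaves instead of line bundles. The key point, Theorem \ref{thm:push}, shows that they remain \emph{monomial} ideals at every step. It can be viewed as a counterpart, for families of nodal curves, of finite generation results for rational varieties with a torus action of complexity one \cite{Pet,IM}.

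Section 2 fixes notation and recalls the results we quote. Section 3 introduces monomial ideals and proves three preliminary lemmas. Section 4 gives the insertion rule and proves Theorem \ref{thm:main}. Section 5 proves Theorems \ref{thm:linear} and \ref{thm:kappa}, and Section 6 works out the case $n=3$.

\section{Background}

\subsection{The boundary of $\Mbar_{0,r+3}$}

For the standard facts in this subsection and the next, see \cite{Kap,Keel,KT}.

We root all dual trees at the leaf $a$ and put $A_r=\{b,c,1,\ldots,r\}$. The boundary $\partial$ of $X_r$ is a simple normal crossings divisor. Its components $D_I$ are indexed by the sets $I\subset A_r$ with $2\leq|I|\leq r+1$, and they generate $\Pic(X_r)$. A \textbf{boundary divisor} will mean any integer combination of the $D_I$.

\begin{definition}
A \textbf{tree of level $r$} is a collection $T$ of such sets $I$, any two of which are nested or disjoint. We identify $I$ with the internal edge having the leaves $I$ below it. The tree is \textbf{trivalent} if $|T|=r$. A \textbf{weighted tree} is a pair $(T,\mu)$ with $\mu\in\ZZ^T$.
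\end{definition}

Trees index the strata of $X_r$. The tree of a point lists the $D_I$ that contain it.

The forgetting map $\pi:X_r\to X_{r-1}$ is the universal curve. Writing $A=A_{r-1}$, its sections are $\sigma_a=D_A$ and $\sigma_i=D_{\{i,r\}}$ for $i\in A$. The remaining boundary components of $X_r$ are vertical, and $\pi^*D_I=D_I+D_{I\cup r}$.

\subsection{Psi, omega, and log canonical classes}

On $X_r$, the cotangent class $\psi_i$ is the sum of the boundary components separating $i$ from any two fixed other markings. It is nef. We have $\omega_r=\psi_r$, and $\omega_l$ is pulled back from $X_l$ for $l<r$. Thus, for each $i\in A$,
\begin{equation}\label{eq:psi}
\psi_a\sim\sum_{I\ni i}D_{I\cup r},\qquad \omega_r\sim\sum_{I\not\ni i}D_{I\cup r},
\end{equation}
where $I$ runs over nonempty proper subsets of $A$. These two classes have degrees $1$ and $r$ on the fibers of $\pi$, and both are trivial on $\sigma_a$. Also $\psi_a=\pi^*\psi_a+\sigma_a$, and the conormal bundle of $\sigma_a\cong X_{r-1}$ is $\psi_a$.

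Since the iterated Kapranov map is an embedding, every positive integer combination of $\omega_1,\ldots,\omega_r$ is very ample. The \textbf{log canonical class} $\kappa=K_{X_r}+\partial$ satisfies
\begin{equation}\label{eq:kappa}
\kappa=\sum_{l=1}^r\omega_l=-(r+1)\psi_a+\sum_I(|I|-1)D_I=\sum_I\frac{(|I|-1)(r+2-|I|)}{r+2}D_I.
\end{equation}

\subsection{Newton--Okounkov bodies}\label{sec:NO}

\begin{definition}
Let $f$ be a nonzero section of a line bundle on $X_n$. Let $j_n$ be its order of vanishing along $\sigma_a$. Dividing by the $j_n$th power of the equation of $\sigma_a$ and restricting gives a nonzero section on $\sigma_a\cong X_{n-1}$, the \textbf{leading coefficient} of $f$. Repeating this process defines $\nu(f)=(j_n,\ldots,j_1)$. For an ample class $L$, put
\[
S(L)=\{(m,\nu(f)):m\geq0,\ 0\neq f\in H^0(X_n,mL)\},
\]
and let $\Delta(L)$ be the closed convex hull of the points $u/m$ with $(m,u)\in S(L)$ and $m>0$.
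\end{definition}

The valuation $\nu$ has one-dimensional leaves, so it takes exactly $\dim W$ values on a space $W$ of sections. We write $\nu(E)$ for its value on the equation of an effective divisor $E$. By \cite[Theorem A]{LM},
\begin{equation}\label{eq:LM}
n!\,\Vol\Delta(L)=\int_{X_n}L^n\qquad\text{for ample }L.
\end{equation}

\begin{proposition}[From {\cite[Theorem 1.1 and Proposition 5.1]{And}} and {\cite[Theorem B]{HK}}]\label{prop:And}
Let $Y$ be a complex projective variety embedded by a very ample line bundle. Suppose that the value semigroup $S$ of its homogeneous coordinate ring, for a $\ZZ^{\dim Y}$-valued valuation with one-dimensional leaves, is finitely generated. Then $Y$ has a flat projective degeneration over $\mathbb{A}^1$ to $\Proj\CC[S]$. If $Y$ is smooth, it has a completely integrable system, continuous on $Y$ and smooth on a dense open set, whose image is the Newton--Okounkov body.
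\end{proposition}

\section{Preliminaries on monomial ideals}

\begin{definition}
A \textbf{monomial sheaf} on $X_r$ is a finite sum $\cF=\sum_s\cO(-E_s)$ inside the sheaf of rational functions, where the $E_s$ are boundary divisors. The empty sum is allowed. It is a \textbf{monomial ideal of height at most $M$} if the $E_s$ can be chosen with $0\leq E_s\leq M\partial$. A weighted tree $(T,\mu)$ \textbf{belongs to} $\cF$ if $\mu\geq E_s|_T$ for some $s$, where $E|_T$ lists the coefficients of $E$ indexed by $T$.
\end{definition}

At a point with tree $T$, local equations $t_I$ for the divisors $D_I$ with $I\in T$ are part of a regular system of parameters. So $(T,\mu)$ belongs to $\cF$ exactly when $t^\mu$ lies in the stalk of $\cF$. In particular,
\begin{equation}\label{eq:member}
\cO(-E)\subseteq\cF\iff (T,E|_T)\text{ belongs to }\cF\text{ for every tree }T.
\end{equation}
Similarly, a function lies in the stalk exactly when every term of its formal expansion does.

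We need three lemmas. The first is standard.

\begin{lemma}\label{lem:monoid}
Finite generation of submonoids of lattices is preserved by linear images, linear preimages, and finite intersections. If $S'\subseteq S$ are such submonoids and every element of $S$ has a positive multiple in $S'$, then $S$ is finitely generated if and only if $S'$ is.
\end{lemma}

\begin{proof}
A submonoid of a lattice is finitely generated if and only if the cone it spans is finitely generated \cite[Corollary 2.10]{BG}. Passing to the rational cone commutes with the three operations, and $S$ and $S'$ span the same cone.
\end{proof}

The second uses restriction to strata, in the manner of \cite{FG}.

\begin{lemma}\label{lem:nef}
If $E$ is a boundary divisor on $X_r$ with $0\leq E\leq M\partial$, then $3M\kappa-E$ is nef.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible curve, and let $Z$ be the smallest closed stratum containing it. Then $Z$ is a product of spaces $X_l$, and by adjunction $\kappa|_Z$ is the sum of their log canonical classes. Every coefficient in the last expression of \eqref{eq:kappa} is at least $1/3$. So $3M\kappa|_Z$ is a combination of the boundary components of $Z$ with all coefficients at least $M$.

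The $D_I$ that meet $Z$ without containing it restrict to distinct boundary components of $Z$. After subtracting their contribution to $E$, we still have an effective divisor on $Z$ whose support does not contain $C$. If $D_I\supseteq Z$, then $-D_I|_Z$ is a sum of two psi classes, which is nef. Hence $(3M\kappa-E)\cdot C\geq0$.
\end{proof}

\begin{lemma}\label{lem:vanish}
Let $N_1,\ldots,N_p$ be ample line bundles on a projective variety, and grade $\mathcal{S}=\mathrm{Sym}(N_1\oplus\cdots\oplus N_p)$ by giving each $N_s$ a positive degree. If $\mathcal{M}$ is a finitely generated graded $\mathcal{S}$-module, then $H^i(\mathcal{M}_m)=0$ for all $i>0$ and all large $m$.
\end{lemma}

\begin{proof}
Suppose first that $\mathcal{M}=\mathcal{G}\otimes\mathcal{S}$ with $\mathcal{G}$ coherent. For large $m$, each summand $\mathcal{G}\otimes N_1^{e_1}\otimes\cdots\otimes N_p^{e_p}$ of $\mathcal{M}_m$ has some large exponent. Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, which makes Serre vanishing uniform over nef twists, gives the claim. A general $\mathcal{M}$ is a quotient of a finite sum of shifts of such modules, with finitely generated kernel. We conclude by descending induction on $i$.
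\end{proof}

\section{The main construction}

Throughout this section, $\pi:X_r\to X_{r-1}$ is the forgetting map and $A=A_{r-1}$. For $q\in\ZZ^A$ and $I\subseteq A$, we write $q(I)=\sum_{i\in I}q_i$.

\subsection{Pushing forward a monomial sheaf}

\begin{theorem}\label{thm:push}
Let $\cF$ be a monomial sheaf on $X_r$, and let $p\in X_{r-1}$ be a closed point. Then the stalk $(\pi_*\cF)_p$ is generated by rational functions whose divisors, over $\Spec\cO_p$, are supported on the boundary.
\end{theorem}

\begin{proof}
Let $T$ be the tree of $p$. Generation can be checked after completion, so we base change to $R=\widehat{\cO}_p=B[[t_I:I\in T]]$. Here $B$ is a power series ring in the remaining parameters. Let $\mathfrak{t}$ be the ideal generated by the $t_I$, and let $\epsilon_I$ be the standard basis of $\ZZ^T$, which we order componentwise.

\textbf{Step 1: Coordinates.} Put the marking $a$ at $z=\infty$, and put the markings $i\in A$ at $z=z_i$. The differences $z_i-z_{i'}$ are the Kapranov sections of $\psi_a$. After trivializing $\psi_a$ near $p$, we may therefore take $z_i\in\cO_p$ with
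\[
z_i-z_{i'}=(\text{unit})\cdot\prod_{I\in T,\ I\supseteq\{i,i'\}}t_I.
\]
The components $C_V$ of the fiber over $p$ are indexed by $V\in T\cup\{A\}$. The \textbf{children} of $V$ are the maximal proper subsets of $V$ that are in $T$ or are singletons. Put $\theta_V=\prod_{I\in T,\,I\supseteq V}t_I$. For any $i\in V$, the function $w=(z-z_i)/\theta_V$ is a coordinate on $C_V$. The special points of $C_V$ are $w=\infty$ and one point $p_I$ for each child $I$.

If $I$ is a child of $V$ and $i\in I$, then $x=(z-z_i)/\theta_V$ vanishes at $p_I$. When $I\in T$, the point $p_I$ is the node joining $C_V$ to $C_I$. It has the standard local coordinates $x$ and $y=\theta_I/(z-z_i)$, with $xy=t_I$.

By a \textbf{monomial} we mean a function $g=t^\lambda\prod_{i\in A}(z-z_i)^{q_i}$ with integer exponents. Its divisor is supported on the boundary. Define $\lambda(A)=\lambda$, and $\lambda(I)=\lambda(V)+q(I)\epsilon_I$ whenever $I\in T$ is a child of $V$. Up to units,
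\begin{equation}\label{eq:localform}
g=t^{\lambda(V)}x^{q(I)}\ \text{ at }p_I\in C_V,\qquad g=t^\lambda z^{q(A)}\ \text{ at the marking }a.
\end{equation}
If $g$ lies in $\cF$ at all special points, then it is a section of $\cF$ over $\Spec R$. Indeed, a boundary component through a nonspecial point of $C_V$ contains all of $C_V$.

\textbf{Step 2: Expansions.} Let $Q$ be the finitely generated $R$-module of sections of $\cF$ over $\Spec R$, and let $0\neq f\in Q$. Then $f$ is a polynomial in $R[z]$ divided by a monomial. Substituting $z=z_i+\theta_Vw$ and expanding in the $t_I$ gives
\[
f=\sum_{\mu\in\ZZ^T}f_{V,\mu}(w)\,t^\mu.
\]
Each $f_{V,\mu}$ is a rational function on $\PP^1_B$ that is regular away from the special sections. If it is nonzero, its orders along these sections therefore have sum at most $0$. We write $\ord_I$ for the order along the section of the child $I$.

The set $\Supp_V(f)=\{\mu:f_{V,\mu}\neq0\}$ is bounded below. Changing $i\in V$ translates $w$ by an element of $R$. This does not change the minimal elements $\mu$ of $\Supp_V(f)$, and it changes their coefficients $f_{V,\mu}$ only by the corresponding change of coordinate.

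At $p_I$, using an index $i\in I$, we have the formal expansion $f=\sum h_{\mu,e}t^\mu x^e$ with $h_{\mu,e}\in B$. Here $\sum_eh_{\mu,e}x^e$ is the Laurent series of $f_{V,\mu}$, and $t^\mu x^e$ lies in $\cF$ at $p_I$ whenever $h_{\mu,e}\neq0$. The same holds at the marking $a$, with local coordinate $1/z$. If $p_I$ is a node, then rewriting the terms as
\begin{equation}\label{eq:node}
t^\mu x^e=t^{\mu+e\epsilon_I}y^{-e}
\end{equation}
gives the Laurent series at $y=0$ of the coefficients of $f$ on $C_I$.

\textbf{Step 3: Extending a minimal term down the tree.} We claim the following.

\emph{Let $\mu$ be minimal in $\Supp_V(f)$, let $I$ be a child of $V$, and let $e=\ord_If_{V,\mu}$. Given $\tilde\mu\geq\mu$ and $\tilde e\geq e$, there are integers $(q_i)_{i\in I}$ with sum $\tilde e$ such that any monomial with these exponents and with $\lambda(V)=\tilde\mu$ lies in $\cF$ at $p_I$ and at all special points below $p_I$.}

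By \eqref{eq:localform}, the conclusion depends only on $\tilde\mu$ and $(q_i)_{i\in I}$. The $t_J$, and the functions $(z-z_i)/\theta_V$ with $i\in I$, are regular at the points in question. Multiplying by them, we reduce to the case $\tilde\mu=\mu$ and $\tilde e=e$. The condition at $p_I$ then holds, since $t^\mu x^e$ is a term of $f$. This proves the claim if $I$ is a singleton, and we proceed by induction on $|I|$.

Suppose $I\in T$. By \eqref{eq:node}, $\mu+e\epsilon_I\in\Supp_I(f)$. Choose a minimal element $\mu'\leq\mu+e\epsilon_I$ of $\Supp_I(f)$, and let $e'$ be the order of $f_{I,\mu'}$ at $y=0$. Then $t^{\mu'}y^{e'}$ is a term of $f$ at the node. Using \eqref{eq:node} again, $\Supp_V(f)$ contains
\[
\mu'+e'\epsilon_I\leq\mu+(e+e')\epsilon_I.
\]
Since $\mu$ is minimal, $e+e'\geq0$. Summing over the children $J$ of $I$, we get
\[
\sum_J\ord_Jf_{I,\mu'}\leq-e'\leq e.
\]
So there are integers $e_J\geq\ord_Jf_{I,\mu'}$ with sum $e$. Apply the inductive hypothesis to each child $J$ of $I$, with the minimal element $\mu'$ and the targets $\mu+e\epsilon_I$ and $e_J$. Together, the resulting exponents prove the claim.

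\textbf{Step 4: Reduction.} Let $Q'\subseteq Q$ be the submodule generated by the monomials in $Q$. Let $\delta(f)$ be the least coordinate sum of an element of $\Supp_A(f)$. Finitely many $\mu$ attain it, and each is minimal. Fix one of them, and write
\[
f_{A,\mu}=H(z)\prod_I(z-\bar z_I)^{e_I},\qquad H\in B[z].
\]
Here $I$ runs over the children of $A$, $\bar z_I$ is the common reduction modulo $\mathfrak{t}$ of the $z_i$ with $i\in I$, and $e_I=\ord_If_{A,\mu}$. Fix a child $I_0$, and expand $H=\sum_{l=0}^{\deg H}h_l(z-\bar z_{I_0})^l$.

For each $l$, Step 3 gives a monomial $g_l$ with $\lambda=\mu$, $q(I_0)=e_{I_0}+l$, and $q(I)=e_I$ for the other children, which lies in $\cF$ at all special points other than $a$. It lies in $\cF$ at $a$ as well, because $-q(A)$ is at least the order of $f_{A,\mu}$ at infinity. Thus $g_l\in Q'$.

On $C_A$, the sum $\sum_lh_lg_l$ equals $f_{A,\mu}t^\mu$ plus terms with exponents greater than $\mu$. Subtracting these sums from $f$, for all $\mu$ attaining $\delta(f)$, gives either zero or an element with larger $\delta$.

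Finally, $Q$ lies in a free module $W$ consisting of the polynomials of bounded degree in $R[z]$ divided by one fixed monomial. For every $N$, an element of $W$ with sufficiently large $\delta$ lies in $\mathfrak{t}^NW$. Repeating the reduction therefore gives
\[
f\in\bigcap_N(Q'+\mathfrak{t}^NW)=Q',
\]
where the equality is Krull's intersection theorem for $W/Q'$.
\end{proof}

\subsection{The ideal of leading coefficients}

Fix integers $d,j\geq0$ and an integer $j'$, and put $N=\cO(j\psi_a+d\omega_r)$ on $X_r$. The restriction of $N(-j'\sigma_a)$ to $\sigma_a$ is $\cO(j'\psi_a)$.

\begin{definition}\label{def:derived}
For a monomial ideal $\cJ$ on $X_r$, the \textbf{derived ideal} $\cJ'$ on $X_{r-1}$, with parameters $(d,j,j')$, is defined by
\[
\cJ'\otimes\cO(j'\psi_a)=\operatorname{im}\Bigl(\pi_*\bigl((\cJ\cap\cO(-j'\sigma_a))\otimes N\bigr)\longrightarrow\cO(j'\psi_a)\Bigr).
\]
\end{definition}

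Call $q\in\ZZ^A$ \textbf{balanced} if $q(A)=rd+j-j'$, and define
\begin{equation}\label{eq:G}
G_q=j'\sigma_a+\sum_{\emptyset\neq I\subsetneq A}\bigl(q(I)-d(|I|-1)\bigr)D_{I\cup r}.
\end{equation}
By \eqref{eq:psi}, we have $\sum_Iq(I)D_{I\cup r}\sim q(A)\psi_a$ and $\sum_I(|I|-1)D_{I\cup r}\sim r\psi_a-\omega_r$. For balanced $q$, it follows that
\[
G_q\sim j\psi_a+d\omega_r-j'\pi^*\psi_a.
\]
Let $g_q$ be a rational section of this class with divisor $G_q$. No $D_{I\cup r}$ meets $\sigma_a$, so the leading coefficient of $g_q$ is a nonzero constant.

\begin{proposition}\label{prop:derived}
Let $\cJ$ be a monomial ideal of height at most $M$, and put $M'=M+(r-1)d$.
\begin{enumerate}
\item At a point $p$ with tree $T$, the stalk $\cJ'_p$ is generated by those $t^\mu$ for which there is a balanced $q$ with
\[
\cO\Bigl(-G_q-\pi^*\sum_{I\in T}\mu_ID_I\Bigr)\subseteq\cJ\qquad\text{over }\Spec\cO_p.
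\]
\item The ideal $\cJ'$ is the sum of the sheaves $\cO(-E)$, over all boundary divisors $E$ such that $\cO(-G_q-\pi^*E)\subseteq\cJ$ for some balanced $q$. It has height at most $M'$.
\end{enumerate}
\end{proposition}

\begin{proof}
The ideal $\cJ\cap\cO(-j'\sigma_a)$ is monomial, and $N$ is represented by a boundary divisor. By Theorem \ref{thm:push}, the pushforward in Definition \ref{def:derived} is generated at $p$ by sections whose divisors are supported on the boundary. Those of order greater than $j'$ along $\sigma_a$ map to zero.

Consider one of order exactly $j'$, and let $q_i$ be its order along $\sigma_i$. Since $N$ has fiber degree $rd+j$, the vector $q$ is balanced. After trivializing $\psi_a$ near $p$, the quotient of the section by $g_q$ has no zeros or poles on the generic fiber. It is therefore pulled back from the base, and is a unit times some $t^\mu$. The leading coefficient of the section is then also a unit times $t^\mu$. Conversely, any pair $(q,\mu)$ as in (1) gives the section $t^\mu g_q$. This proves (1).

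By (1), every sheaf $\cO(-E)$ listed in (2) lies in $\cJ'$. For the reverse inclusion, take $p$, $\mu$ and $q$ as in (1). Since $\cJ\subseteq\cO$, we have $\mu\geq0$ and $q\geq0$. Let $E$ have coefficient $\min(\mu_I,M')$ for $I\in T$, and coefficient $M'$ for $I\notin T$. Then $0\leq E\leq M'\partial$ and $t^\mu\in\cO(-E)_p$. It remains to show that $\cO(-G_q-\pi^*E)\subseteq\cJ$.

Write $\cJ=\sum_s\cO(-E_s)$ with $0\leq E_s\leq M\partial$, and let $U$ be any tree of level $r$. Delete from $U$ the vertical components lying over sets $I\notin T$, and call the result $U_0$. The generic point of the stratum of $U_0$ lies over $\Spec\cO_p$. Hence, for some $s$,
\[
E_s\leq G_q+\pi^*\sum_{I\in T}\mu_ID_I\qquad\text{on }U_0.
\]
Now consider a component in $U$. Either it lies in $U_0$ and its coefficient in $G_q+\pi^*E$ agrees with the right side above, or it lies over a set $I$ where $E$ has coefficient $M'$. In the second case $|I|\leq r$, so by \eqref{eq:G} its coefficient is at least $M'-(r-1)d=M$. Thus $E_s\leq G_q+\pi^*E$ on $U$, and \eqref{eq:member} completes the proof.
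\end{proof}

\subsection{The insertion rule}

Part (1) of Proposition \ref{prop:derived} can be stated entirely in terms of trees. Fix nonnegative integers $\dUnd=(d_1,\ldots,d_n)$ and integers $\jUnd=(j_n,\ldots,j_1)$, and set $j_{n+1}=0$.

\begin{definition}
Let $(T,\mu)$ be a weighted trivalent tree of level $r-1$, and let $q\in\ZZ^A$. Put $\mu_{\{i\}}=0$ for $i\in A$. A \textbf{$q$-insertion} into $(T,\mu)$ is formed by attaching the leaf $r$ to the middle of one of the $2r+1$ edges of $T$, and weighting the internal edges of the result as follows.
\begin{enumerate}
\item An edge $I\subsetneq A$ has weight $\mu_I$.
\item An edge $I\cup r$ has weight $\mu_I+q(I)-d_r(|I|-1)$.
\item The edge $A$, which occurs when $r$ is attached next to $a$, has weight $j_r$.
\end{enumerate}
\end{definition}

\begin{definition}\label{def:legal}
A weighted trivalent tree of level $n$ is \textbf{legal} if its weights are nonnegative. For $r=n,\ldots,1$, a weighted trivalent tree of level $r-1$ is \textbf{legal} if there is a $q\in\ZZ^{A_{r-1}}$, with entries summing to $rd_r+j_{r+1}-j_r$, for which all $q$-insertions are legal. We call $\jUnd$ a \textbf{$\dUnd$-pattern} if the unique tree of level $0$ is legal.
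\end{definition}

\begin{example}
Let $n=1$. The three $q$-insertions into the tree with leaves $a,b,c$ have internal weights $j_1$, $q_b$ and $q_c$, and $q_b+q_c=d_1-j_1$. So the patterns are the integers $0\leq j_1\leq d_1$. These are the vanishing orders of sections of $\cO(d_1)$ on $X_1=\PP^1$.
\end{example}

Let $\cJ^{(n)}=\cO_{X_n}$, and let $\cJ^{(r-1)}$ be the derived ideal of $\cJ^{(r)}$ with parameters $(d_r,j_{r+1},j_r)$. Once an ideal is zero, as happens when some $j_r$ is negative, we take all later ones to be zero.

\begin{lemma}\label{lem:legal}
A weighted trivalent tree of level $r$ is legal if and only if it belongs to $\cJ^{(r)}$. In particular, $\jUnd$ is a $\dUnd$-pattern if and only if $\cJ^{(0)}\neq0$.
\end{lemma}

\begin{proof}
We use descending induction on the level. Apply Proposition \ref{prop:derived}(1) at the point with trivalent tree $T$. The containment there can be checked at the $2r+1$ special points of the fiber. By \eqref{eq:G}, the restrictions of $G_q+\pi^*\sum\mu_ID_I$ to the trees of these points are the $q$-insertions into $(T,\mu)$. The containment is preserved by increasing $\mu$, so it describes all monomials in the stalk.
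\end{proof}

Legality at level $r$ depends only on the $d_l$ and $j_l$ with $l>r$. If legal trees of level $r$ exist, let $\alpha_r$ be the least weight they place on the edge $A_{r-1}$, and let $\beta_r$ be the least weight they place on the edge $\{b,r\}$.

\begin{corollary}\label{cor:GT}
The sequence $\jUnd$ is a $\dUnd$-pattern if and only if, successively for $r=n,\ldots,1$,
\[
\alpha_r\leq j_r\leq rd_r+j_{r+1}-(r+1)\beta_r.
\]
\end{corollary}

\begin{proof}
Legality at level $r$ is invariant under permutations of $A_r$. So if $\cJ^{(r)}$ is nonzero, it equals $\cO(-\alpha_r\sigma_a-\beta_r\sum_i\sigma_i)$ over the interior of $X_{r-1}$. By Proposition \ref{prop:derived}(1) at an interior point, $\cJ^{(r-1)}\neq0$ exactly when $j_r\geq\alpha_r$ and some balanced $q$ has all $r+1$ entries at least $\beta_r$.
\end{proof}

\subsection{Finite generation}

To run the induction, we enlarge the class of section rings under consideration. Fix an integer $M\geq0$ and positive integers $d_1,\ldots,d_n$ such that
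\begin{equation}\label{eq:steepM}
d_r>3M_r\quad(1\leq r\leq n),\qquad\text{where }M_r=M+\sum_{l>r}(l-1)d_l.
\end{equation}
Let $L_r=d_1\omega_1+\cdots+d_r\omega_r$ on $X_r$.

\begin{definition}
An \textbf{admissible family} on $X_r$ is given by a lattice $\Lambda$, linear maps $m,j:\Lambda\to\ZZ$, and finitely many \textbf{generators} $(\gamma_s,E_s)$. Here $\gamma_s\in\Lambda$, each $E_s$ is a boundary divisor, and
\[
m(\gamma_s)\geq1,\qquad j(\gamma_s)\geq0,\qquad 0\leq E_s\leq m(\gamma_s)M_r\partial.
\]
For $\gamma\in\Lambda$, let $\cJ_\gamma$ be the sum of the sheaves $\cO(-\sum_se_sE_s)$ over all expressions $\gamma=\sum_se_s\gamma_s$ with $e_s\in\ZZ_{\geq0}$. Put
\[
\cA_\gamma=\cJ_\gamma\otimes\cO\bigl(j(\gamma)\psi_a+m(\gamma)L_r\bigr),\qquad S(\cA)=\{(\gamma,\nu(f)):0\neq f\in H^0(\cA_\gamma)\},
\]
where $\nu(f)$ is computed in the ambient line bundle.
\end{definition}

For each value of $m(\gamma)$, only finitely many $\cJ_\gamma$ are nonzero. For the value $0$, the only one is $\cJ_0=\cO$.

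\begin{lemma}\label{lem:H1}
In an admissible family, the classes $j(\gamma_s)\psi_a+m(\gamma_s)L_r-E_s$ are ample, and $H^1(\cA_\gamma)=0$ whenever $m(\gamma)$ is sufficiently large.
\end{lemma}

\begin{proof}
For $l\leq r$ we have $d_l>3M_l\geq3M_r$, so $L_r-3M_r\kappa$ is ample. The classes $j(\gamma_s)\psi_a$ and $3m(\gamma_s)M_r\kappa-E_s$ are nef, the latter by Lemma \ref{lem:nef}. This proves ampleness. The algebra $\bigoplus_\gamma\cA_\gamma$ is a quotient of the symmetric algebra on the corresponding line bundles, so Lemma \ref{lem:vanish} applies.
\end{proof}

For $(\gamma,j')\in\Lambda\times\ZZ$, let $\cJ'_{\gamma,j'}$ be the derived ideal of $\cJ_\gamma$ with parameters $(m(\gamma)d_r,j(\gamma),j')$. It is understood to be zero if $\cJ_\gamma=0$.

\begin{lemma}\label{lem:closed}
The ideals $\cJ'_{\gamma,j'}$ form an admissible family on $X_{r-1}$, with linear maps $(\gamma,j')\mapsto m(\gamma)$ and $(\gamma,j')\mapsto j'$.
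\end{lemma}

\begin{proof}
For a tree $U$ of level $r$, let $\Gamma_U$ be the monoid generated by the $(\gamma_s,E_s)$, all pairs $(0,D_I)$, and the pairs $(0,-D_I)$ with $I\notin U$. By \eqref{eq:member}, we have $\cO(-E)\subseteq\cJ_\gamma$ exactly when $(\gamma,E)\in\bigcap_U\Gamma_U$.

Let $\Sigma$ be the set of tuples $(\gamma,j',q,E)$, with $E$ a boundary divisor on $X_{r-1}$, such that $q$ is balanced and
\[
(\gamma,\,G_q+\pi^*E)\in\bigcap_U\Gamma_U.
\]
Both the balancing condition and the divisor $G_q+\pi^*E$ are linear in the tuple. So $\Sigma$ is a finitely generated monoid by Lemma \ref{lem:monoid}. By Proposition \ref{prop:derived}(2), $\cJ'_{\gamma,j'}$ is the sum of the $\cO(-E)$ over the tuples of $\Sigma$ that begin with $(\gamma,j')$. Hence $\bigoplus\cJ'_{\gamma,j'}$ is an algebra generated by finitely many of its graded pieces.

A nonzero piece has $0\leq j'\leq rm(\gamma)d_r+j(\gamma)$. So the only nonzero piece with $m(\gamma)=0$ is $\cJ'_{0,0}=\cO$. Since $\cJ_\gamma$ has height at most $m(\gamma)M_r$, Proposition \ref{prop:derived}(2) bounds the height of $\cJ'_{\gamma,j'}$ by
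\[
m(\gamma)\bigl(M_r+(r-1)d_r\bigr)=m(\gamma)M_{r-1}.
\]
Writing each generating piece as a sum of sheaves $\cO(-E)$ within this bound gives the required generators.
\end{proof}

Deriving $r$ times gives an admissible family on the point $X_0$, indexed by $\Lambda\times\ZZ^r$. Let $\widehat S(\cA)$ be the set of indices at which its ideal is nonzero. By the definition of an admissible family, $\widehat S(\cA)$ is a finitely generated monoid.

\begin{theorem}\label{thm:fg}
For every admissible family, $S(\cA)\subseteq\widehat S(\cA)$, and the two monoids agree in all sufficiently large degrees $m(\gamma)$. Consequently $S(\cA)$ is finitely generated.
\end{theorem}

\begin{proof}
We induct on $r$, the case $r=0$ being immediate. Let $\cA'$ be the derived family. Filter $\pi_*\cA_\gamma$ by the subsheaves $F^{j'}$ of sections vanishing to order at least $j'$ along $\sigma_a$. This filtration is finite. Since $L_r=\pi^*L_{r-1}+d_r\omega_r$, Definition \ref{def:derived} gives
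\[
F^{j'}/F^{j'+1}\cong\cA'_{\gamma,j'}.
\]
So a section of $\cA_\gamma$ of order $j'$ has its leading coefficient in $H^0(\cA'_{\gamma,j'})$. This shows that $S(\cA)\subseteq S(\cA')$.

Now let $m(\gamma)$ be large. By Lemmas \ref{lem:H1} and \ref{lem:closed}, $H^1(\cA'_{\gamma,j'})=0$ for every $j'$. Descending induction on $j'$ gives $H^1(F^{j'})=0$ for every $j'$. Hence each map $H^0(F^{j'})\to H^0(\cA'_{\gamma,j'})$ is surjective, and $S(\cA)$ agrees with $S(\cA')$ in large degrees. The inductive hypothesis gives the first assertion.

Every element of $\widehat S(\cA)$ therefore has a positive multiple in $S(\cA)$, and Lemma \ref{lem:monoid} gives finite generation.
\end{proof}

\subsection{Constructing the degeneration}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:volume}]
Take $M=0$, so that \eqref{eq:steepM} becomes \eqref{eq:steep}. Take $\Lambda=\ZZ$, let $m$ be the identity, let $j=0$, and use the single generator $(1,0)$. Then $\cA_m=\cO(mL)$ for $m\geq0$, and $S(\cA)=S(L)$. Theorem \ref{thm:fg} gives (1), and together with Lemma \ref{lem:legal} it gives (2).

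The class $L$ is very ample, and its homogeneous coordinate ring agrees with its section ring in large degrees. By Lemma \ref{lem:monoid}, the value semigroup of the coordinate ring is also finitely generated, and it defines the same projective toric variety. Proposition \ref{prop:And} gives (3) and the integrable system. The volume formula follows from \eqref{eq:LM} and Proposition \ref{prop:known}.
\end{proof}

The same argument applies to further compactifications of $M_{0,n+3}$.

\begin{corollary}
The blow-up $Y$ of $X_n$ along any nonzero monomial ideal $\cJ$ has a toric degeneration.
\end{corollary}

\begin{proof}
Write $\cJ=\sum_s\cO(-E_s)$ with $0\leq E_s\leq M\partial$, and choose $\dUnd$ satisfying \eqref{eq:steepM}. The generators $(1,E_s)$ give the admissible family $\cA_m=\cJ^m\otimes\cO(mL_n)$. The variety $Y$ embeds in the projectivization of the ample bundle $\bigoplus_s\cO(L_n-E_s)$. The resulting ample class $H$ has $H^0(Y,mH)=H^0(\cA_m)$ for large $m$. By Theorem \ref{thm:fg} and Lemma \ref{lem:monoid}, Proposition \ref{prop:And} applies to a very ample multiple of $H$.
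\end{proof}

\section{Varying the polarization}

\begin{definition}\label{def:tame}
For a rational polyhedral cone $\cC\subseteq\Pic(X_n)_\RR$, let
\[
S(\cC)=\{(D,\nu(f)):D\in\cC\cap\Pic(X_n),\ 0\neq f\in H^0(X_n,D)\}.
\]
An ample class is \textbf{tame} if it lies in the interior of a cone $\cC$ for which $S(\cC)$ is finitely generated.
\end{definition}

If $L$ is tame, then $S(L)$ is finitely generated by Lemma \ref{lem:monoid}. Proposition \ref{prop:And} then applies to a very ample multiple of $L$.

\subsection{A linear family of polytopes}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $L$ satisfy \eqref{eq:steep}. By \eqref{eq:kappa}, there are a positive integer $e$ and a boundary divisor $E\geq\partial$ with $E\sim e\kappa$. Choose $M$ with $E+\partial\leq M\partial$. The inequalities \eqref{eq:steep} are strict, so the coefficients of $hL+e\kappa$ satisfy \eqref{eq:steepM} for a large integer $h$.

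Using these coefficients, define an admissible family as follows. Let the $E_s$ be the divisors $E\pm D_I$, and let $\Lambda$ be free on the $\gamma_s$, with $m(\gamma_s)=1$ and $j=0$. The nonzero $\cA_\gamma$ are then the line bundles given by nonnegative integer combinations of the classes $hL\mp D_I$. These classes are ample by Lemma \ref{lem:H1}, and they span a cone $\cC$ with $L$ in its interior.

For $\gamma=\sum_se_s\gamma_s$, computing $\nu$ in $\cA_\gamma$ instead of the ambient line bundle changes it by $\sum_se_s\nu(E_s)$, which is linear in $\gamma$. So a linear image of $S(\cA)$ is a submonoid of $S(\cC)$ that contains a positive multiple of each element. By Theorem \ref{thm:fg} and Lemma \ref{lem:monoid}, $S(\cC)$ is finitely generated. Thus $L$ is tame.

Let $K$ be the rational polyhedral cone spanned by $S(\cC)$. Every rational point of $K$ has a multiple in $S(\cC)$. So the fiber of $K\to\cC$ over a rational class $D$ is $\Delta(D)$, and we use the same notation for the fibers over real classes.

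Choose a maximal cone $\cC_0$ of a subdivision of $\cC$ that refines the images of all faces of $K$. For any linear functional on $\RR^n$, its maximum on $\Delta(D)$ is a piecewise linear function of $D$, whose domains of linearity are images of faces of $K$. It is therefore linear on $\cC_0$. Since support functions determine polytopes, $\Delta$ is Minkowski linear on $\cC_0$.

As $\cC_0$ is full-dimensional, $\Delta|_{\cC_0}$ has a unique linear extension $P$. By \eqref{eq:LM}, the polynomials $\MV(P(D),\ldots,P(D))$ and $\int D^n$ agree at the rational points of $\cC_0$, and hence everywhere. Polarizing gives the formula.
\end{proof}

\subsection{The log canonical class}

We use the fact that the Cox ring of $\Mbar_{0,N}$ is not finitely generated for $N\geq10$ \cite{HKL}, which extends the theorem of Castravet and Tevelev \cite{CT}.

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
We show that if $\kappa$ is tame on $X_n$, then the Cox ring of $X_{n-1}=\Mbar_{0,n+2}$ is finitely generated.

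Let $D\in\Pic(X_{n-1})$ and $d\geq0$. On $X_{n-1}$, put $F=\sum_I(|I|-1)D_I$, so that $F\sim\kappa+n\psi_a$ by \eqref{eq:kappa}. On $X_n$, the class
\[
\pi^*D+d\kappa=\pi^*(D+d\kappa)+d\omega_n
\]
has fiber degree $nd$. A nonzero section $f$ of order $nd$ along $\sigma_a$ thus has no other zeros on the generic fiber. So $f=g_0\,\pi^*h$, where $g_0$ is the rational section $g_q$ for $q=0$ and parameters $(d,0,nd)$, and $h$ is a rational section of $D+dF$. By \eqref{eq:G}, such a product is regular exactly when $\operatorname{div}(h)\geq dF$. The sections $f$ therefore correspond to the nonzero $s\in H^0(X_{n-1},D)$, with
\[
\nu(f)=\bigl(nd,\ \nu(s)+d\nu(F)\bigr).
\]

Suppose that $\kappa$ is interior to a cone $\cC$ with $S(\cC)$ finitely generated. By the last formula and Lemma \ref{lem:monoid}, the monoid
\[
\{(D,d,\nu(s)):d\geq0,\ \pi^*D+d\kappa\in\cC,\ 0\neq s\in H^0(X_{n-1},D)\}
\]
is finitely generated. For every $D$, the condition $\pi^*D+d\kappa\in\cC$ holds once $d$ is large. Forgetting $d$, we see that the monoid of all pairs $(D,\nu(s))$ on $X_{n-1}$ is finitely generated.

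Choose sections realizing a finite set of generators. In each space $H^0(X_{n-1},D)$, their products attain every value of $\nu$, and so they span it. These sections generate the Cox ring, which is impossible for $n+2\geq10$.
\end{proof}

\section{The case $n=3$}

We finish by carrying out the insertion rule on $\Mbar_{0,6}$. Assume \eqref{eq:steep}, and write $x_+=\max(x,0)$.

At level $3$ we have $\alpha_3=\beta_3=0$, so $0\leq j_3\leq3d_3$. A weighted tree of level $2$ is legal when its weights are nonnegative and some $q\geq0$ with sum $3d_3-j_3$ satisfies $\mu_I\geq d_3(|I|-1)-q(I)$ on both internal edges. Hence
\[
\alpha_2=(j_3-d_3)_+,\qquad\beta_2=(j_3-2d_3)_+.
\]
If the two edges are a pair inside a triple, legality says that their weights are at least $\beta_2$ and $\alpha_2$, respectively. If they are disjoint pairs, it says that both weights are at least $\beta_2$ and that their sum is at least $\alpha_2$.

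Next, consider the tree of level $1$ whose internal edge $\{b,c\}$ has weight $\mu$. We must choose $q$ with $q_b+q_c+q_1=2d_2+j_3-j_2$. The five $q$-insertions are legal exactly when
\[
j_2\geq\alpha_2,\qquad\mu,q_b,q_c,q_1\geq\beta_2,\qquad\mu+q_1\geq\alpha_2,\qquad\mu+q_b+q_c-d_2\geq\alpha_2.
\]
Put $e=j_2-j_3-d_2$. Eliminating $q$ and using $d_2\geq\beta_2$, we find
\[
\alpha_1=\beta_1=\max\bigl(\beta_2,\ \alpha_2+\beta_2+e,\ \alpha_2+\lceil e/2\rceil\bigr).
\]
By Corollary \ref{cor:GT}, the $\dUnd$-patterns are the integer solutions of
\begin{align*}
0&\leq j_3\leq3d_3,\\
(j_3-d_3)_+&\leq j_2\leq2d_2+j_3-3(j_3-2d_3)_+,\\
\beta_1&\leq j_1\leq d_1+j_2-2\beta_1.
\end{align*}

The polytope $\Delta(L)$ is cut out by the same inequalities with the ceiling removed. The ceiling excludes some lattice points on its boundary, which is why Theorem \ref{thm:main} allows a nonnormal limit. Integrating gives
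\[
3!\,\Vol\Delta(L)=d_3^3+9d_2d_3^2+9d_2^2d_3+6d_1d_3^2+36d_1d_2d_3.
\]
After dividing by the multinomial coefficients, we recover the numbers $1,3,3,2,6$ of slide trees of types $(0,0,3)$, $(0,1,2)$, $(0,2,1)$, $(1,0,2)$ and $(1,1,1)$, in agreement with Corollary \ref{cor:volume}.

\end{document}
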